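\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Crossing clusters in critical bond percolation on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the crossing clusters of critical bond percolation on a strip of the square lattice, using the ghost algebra to weight each top-to-bottom string according to the parity of its upper endpoint. We first prove the formulas of de Gier, Nienhuis and Ponsaing for the mean boundary-to-boundary current, at every width and with arbitrary inhomogeneities. We then give each crossing cluster a weight $b>1$, and show that the free energy per unit length at width $n$ is $-\pi h(b)/(n+\frac12)+O(n^{-3}\log n)$, where $h(b)$ is the exponent predicted by conformal field theory. The leading term persists in a complex neighbourhood of $b=1$, so every cumulant of the number of crossing clusters has its predicted limit. In particular, the mean and variance per unit aspect ratio tend to $\sqrt3/4$ and $\sqrt3/2-9/(4\pi)$.
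\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Many natural questions about critical percolation are non-local, and are conveniently expressed using a lattice loop model whose strings are the interfaces between clusters. One such question asks how many distinct clusters cross a long strip.

Take the points $(k,j)$ with $0\le k\le M$, $0\le j\le n$ and $k+j$ even, where $M$ is even, and join $(k,j)$ to $(k+1,j\pm1)$ by bonds. This is a rectangle cut from the square lattice along its diagonals. Each bond is open with probability $\frac12$, independently. A \textit{crossing cluster} is an open cluster that meets both the top row $j=0$ and the bottom row $j=n$. Writing $N_M$ for the number of these, we study
\begin{align}
f_n(b):=\lim_{M\to\infty}\frac1M\log\E\big[b^{N_M}\big],\qquad b>0.
\end{align}

Aizenman \cite{Aizenman} showed that arbitrarily many crossing clusters can coexist at criticality. Cardy \cite{Cardy98,Cardy00} used conformal field theory to predict their statistics, including the mean density $\sqrt3/(4n)$, which governs the conductance at the spin quantum Hall transition. The prediction, which is also a case of the two-boundary theory of Dubail, Jacobsen and Saleur \cite{DJS}, is that $nf_n(b)\to-\pi h(b)$, where
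\begin{align}
h(b):=\frac{9\vartheta^2-\pi^2}{24\pi^2},\qquad 2\cos\vartheta=3b-2. \label{eq:h}
\end{align}
Here $\vartheta\in[0,\pi)$ for $b\le\frac43$ and $\vartheta$ is imaginary for $b>\frac43$, so that $h$ is analytic for $b>0$. For site percolation on the triangular lattice, leading-order statements of this kind are accessible through Smirnov's conformal invariance theorem \cite{Smirnov}; see \cite{HS} for the mean. A scaling limit does not by itself give formulas at finite width, or the size of the corrections.

On the square lattice, de Gier, Nienhuis and Ponsaing \cite{dGNP} found exact expressions for the mean current carried by the interfaces that cross a strip of finite width. Their work builds on the ground state of the two-boundary loop model \cite{Cantini,dGPS}, and is conditional on a symmetry assumption. Gorin and Panova \cite{GP} later determined the large-width asymptotics of those expressions.

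Our starting point is the ghost algebra of Nurcombe \cite{Nurcombe}. The top-to-bottom strings of the loop model are alternately the left and right sides of crossing clusters, and the two kinds are distinguished by the parity of their upper endpoints. In the ghost algebra, such strings are removed one at a time, leaving markers called \textit{ghosts} that preserve the parities of the other endpoints. We can therefore give the weight $b$ to the odd strings only, and obtain $\E[b^{N_M}]$ exactly from a commuting family of transfer tangles, for either parity of $n$. The module we use is a diagrammatic form of the $2^n$-dimensional representation studied by de Gier and Nichols \cite{dGN}.

The leading eigenvalue then satisfies functional relations of a familiar type; compare Nepomechie \cite{Nepomechie} and Cao, Yang, Shi and Wang \cite{CYSW}. Their linearisation at $b=1$ determines the current. For general $b$, they can be turned into integral equations and analysed by the dilogarithm method of Kl\"umper and Pearce \cite{KP}, as Morin-Duchesne, Kl\"umper and Pearce did for percolation with other boundary conditions \cite{MKP}. That method needs certain functions to have no zeros in a strip of the complex plane, which is usually inferred from numerical data. We prove this property by counting zeros.

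We obtain three results. Theorem \ref{thm:current} proves the current formulas of \cite{dGNP} unconditionally. Theorem \ref{thm:main} proves the prediction \eqref{eq:h} for every $b>1$, with a relative error $O(n^{-2}\log n)$ once $n$ is replaced by $n+\frac12$. Theorem \ref{thm:cumulants} extends the limit to a neighbourhood of $b=1$, and gives all the cumulants. We know of no earlier proof of these statements. We do not prove the prediction for the remaining values of $b$ in $(0,1)$.

The paper is arranged as follows. Section \ref{s:model} sets up the loop model, and Section \ref{s:relations} derives its functional relations. Section \ref{s:current} treats the current, and Section \ref{s:genfun} treats $f_n$. Appendix \ref{app:PF} shows that the leading eigenvalue is simple, and Appendix \ref{app:int} evaluates an integral.

\subsection{Terminology and notation}
We fix $\lambda=\pi/3$, and write $\tau=3b-2$. Nodes and rows are numbered from the top. Diagrams are attached on the right of a state, and in a product of operators the rightmost factor acts first. A \textit{crossing arc} is a string joining the top boundary to the bottom boundary.

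\section{The loop model}\label{s:model}

\subsection{Patterns and ghosts}
We use the generalised ghost algebra of \cite[App.~D]{Nurcombe}. Its diagrams consist of non-crossing strings, which may end on the top and bottom boundaries, and ghosts, which lie on these boundaries. The endpoints and ghosts on each boundary are numbered from the left, and their total number is even. In a product, each loop and each string with both ends on the boundaries is replaced by a weight, and a ghost is left at each deleted endpoint. The weights may depend on the parities of the endpoints, and the product is associative.

We give the weight $b$ to a crossing arc whose upper endpoint is odd, and call such an arc \textit{odd}. All other crossing arcs, all loops and all arcs with both ends on one boundary have weight 1.

A \textit{pattern} is a half-diagram with $n$ nodes on its right side, each joined to another node or to a boundary. A boundary with an odd number of strings carries one ghost, at its far left. Let $V_n$ be the span of the patterns. Let $e_1,\dots,e_{n-1}$ be the Temperley-Lieb generators. Let $e_0$ attach both copies of node 1 to the top boundary, and let $e_n$ attach both copies of node $n$ to the bottom boundary.

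These operators act on $V_n$ and satisfy $e_j^2=e_j$. Indeed, a deleted arc with both ends on one boundary leaves two ghosts with no surviving string between them, and these cancel. A deleted crossing arc lies to the left of every surviving string.

\subsection{Transfer tangle}
There are two bulk squares,
\begin{align}
\sA=\begin{tikzpicture}[baseline=2.5mm,scale=0.7]
\draw[gray] (0,0) rectangle (1,1);
\draw[very thick] (0.5,1) arc (180:270:0.5);
\draw[very thick] (0,0.5) arc (90:0:0.5);
\end{tikzpicture}\;,\qquad\qquad
\sB=\begin{tikzpicture}[baseline=2.5mm,scale=0.7]
\draw[gray] (0,0) rectangle (1,1);
\draw[very thick] (0,0.5) arc (-90:0:0.5);
\draw[very thick] (0.5,0) arc (180:90:0.5);
\end{tikzpicture}\;,
\end{align}
so that $\sA$ joins its top edge to its right edge, and $\sB$ joins its top edge to its left edge. A boundary triangle either joins its two strings to each other or \textit{attaches} both to the boundary. Let
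\begin{align}
p(u)=\frac{\sin(\lambda-u)}{\sin(\lambda+u)},\qquad q_i(u)=\frac{\sqrt3\,\sin 2u}{\cos2\zeta_i+\cos(2u-\lambda)},\qquad i=1,2,
\end{align}
and note that $p(\lambda-u)=1-p(u)$.

The \textit{transfer tangle} $T(u)=T(u;z_1,\dots,z_n)$ consists of two columns of $n$ squares, with a triangle at each end. In row $j$, the left square is $\sA$ with weight $p(u-z_j)$, and the right square is $\sB$ with weight $p(u+z_j)$. The top triangle attaches with weight $q_1(\lambda-u)$, and the bottom one with weight $q_2(u)$. In each case, the other choice has the complementary weight, so that the two weights sum to 1. Reflection in a vertical line takes $T(u;z)$ to $T(u;-z)$.

Define
\begin{align}
R_j(u)=1+(1-p(u))(e_j-1),\quad K_0(u)=1+q_1(u)(e_0-1),\quad K_n(u)=1+q_2(u)(e_n-1).
\end{align}
Each is inverted by $u\mapsto-u$. Up to normalisation, these are the Temperley-Lieb face operator and Solution I of \cite[Thm.~5.1]{Nurcombe}, with $c_1=1$ and $c_2=c_3=c_4=0$. They therefore satisfy the Yang-Baxter equation (YBE) and the boundary Yang-Baxter equations (BYBEs). As usual \cite{Sklyanin,BPO}, it follows that $T(u)T(v)=T(v)T(u)$. Moving an $R_j$, $K_0$ or $K_n$ through the tangle gives
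\begin{align}
R_j(z_j-z_{j+1})\,T(u;z)&=T(u;\dots,z_{j+1},z_j,\dots)\,R_j(z_j-z_{j+1}),\nonumber\\
K_0(-z_1)\,T(u;z)&=T(u;-z_1,z_2,\dots)\,K_0(-z_1),\label{eq:exchange}\\
K_n(z_n)\,T(u;z)&=T(u;\dots,z_{n-1},-z_n)\,K_n(z_n).\nonumber
\end{align}

The parameters are \textit{physical} if all bulk weights lie in $(0,1)$ and both attaching weights lie in $(0,1]$. For physical parameters and $b>0$, Appendix \ref{app:PF} shows that the transfer tangle has a simple eigenvalue that is strictly largest in modulus, with a non-negative eigenvector $\psi$. By commutativity,
\begin{align}
T(u)\psi=t(u)\psi
\end{align}
for every $u$. The function $t$ is analytic in $b$, and $t\equiv1$ at $b=1$.

\subsection{Percolation}
At the \textit{homogeneous point} $u=\lambda/2$, $z=0$, $\zeta_1=\zeta_2=\pi/6$, all bulk weights are $\frac12$ and every triangle attaches. Each square contains one bond of the lattice from Section \ref{s:intro} as a diagonal, and we draw its strings parallel to the bond exactly when the bond is open.

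The operator $W=e_0e_2e_4\cdots$ sends every pattern to a positive multiple of a single pattern $\sigma$. Placing $\sigma$ at the left end of the rectangle and $W$ at the right end closes the strings around the sites on these ends. A top endpoint is then odd exactly when it has a site immediately to its left. Hence the odd crossing arcs are the right sides of the crossing clusters, and
\begin{align}
\E\big[b^{N_{2m}}\big]\,\sig𝑚a=W\,T(\lambda/2)^m\sigma. \label{eq:perc}
\end{align}
It follows that $\log\E[b^{N_{2m}}]=m\log t(\lambda/2)+O(1)$ as $m\to\infty$, uniformly in a complex neighbourhood of each $b>0$. Thus $f_n=\frac12\log t(\lambda/2)$, and the derivatives of $f_n(e^s)$ at $s=0$ are the cumulants of $N_M$ per unit length.

\section{Functional relations}\label{s:relations}
Let
\begin{align}
c=\cos(2u-\lambda),\qquad \Delta(c)=(c+\cos2\zeta_1)(c+\cos2\zeta_2)\prod_{j=1}^n(c+\cos2z_j).
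\end{align}

\begin{proposition}\label{prop:relations}
The transfer tangle has the following properties.
\begin{enumerate}
\item[(i)] $T(\lambda-u)=T(u)$, and $T(u)=1+(c^2-\frac14)\,\mathcal P(c)/\Delta(c)$ for a matrix polynomial $\mathcal P$ of degree at most $n$.
\item[(ii)] $T(z_j)T(-z_j)=1$ for each $j$, when the parameters are generic.
\item[(iii)] $t(u)\to\tau$ as $u\to i\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $R(w)$ act on the two vertical strands of the tangle. When it is applied to a triangle, its second term closes the triangle off, with total weight 1. Hence $R(2u-\lambda)$ changes the attaching weight $q_i(u)$ to $p(2u-\lambda)q_i(u)=q_i(\lambda-u)$. Insert $R(2u-\lambda)R(\lambda-2u)=1$ above the bottom triangle, and move the second factor to the top using the YBE. This exchanges the two columns and changes both triangles, giving $T(\lambda-u)$.

Now $\Delta T$ is a $\pi$-periodic trigonometric polynomial in $u$, and $T$ is bounded as $u\to\pm i\infty$. By the symmetry just proved, $\Delta T$ is a polynomial in $c$ of degree at most $n+2$. At $u=0$ and $u=\pi/2$, we have $q_2=0$, and the rows cancel one at a time from the bottom by inversion. Thus $T=1$ at $c=\pm\frac12$ for generic parameters. The stated form follows, and holds for all parameters by continuity.

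(ii) By \eqref{eq:exchange}, we may take $j=1$. At $u=z_1$, the left square in row 1 is $\sA$. The right square and the top triangle then combine to give $K_0(z_1)$, because $(1-p(2z_1))\,q_1(\lambda-z_1)=q_1(z_1)$. Hence
\begin{align}
T(z_1)=K_0(z_1)R_1(z_1+z_2)\cdots R_{n-1}(z_1+z_n)K_n(z_1)R_{n-1}(z_1-z_n)\cdots R_1(z_1-z_2).
\end{align}
By reflection, $T(-z_1)$ is the reversed product with all arguments negated, which is the inverse.

(iii) As $u\to i\infty$, we have $p(u)\to\omega:=e^{-i\pi/3}$, with $1-\omega=\bar\omega$. The bottom and top attaching weights tend to $q:=1-\omega^2$ and $\bar q$, with $q\bar q=3$. The limit $Z$ of $T(u)$ does not depend on $z$, so it commutes with every $e_j$, by \eqref{eq:exchange}. The operator $W'=e_1e_3e_5\cdots$ sends every pattern to a positive multiple of one pattern $\sigma'$. Therefore $Z\sigma'=\tau'\sigma'$ for some scalar $\tau'$. Since $W'\psi$ is a nonzero multiple of $\sigma'$, we have $t(i\infty)=\tau'$.

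The pattern $\sigma'$ joins nodes $1$ and $2$, nodes $3$ and $4$, and so on, and joins node $n$ to the bottom if $n$ is odd. Apply two vertically adjacent squares of $Z$ to one of these small arches. Three of the four configurations have the same connectivity, with total weight $\omega^2+1+\bar\omega^2=0$. The fourth has weight 1, and moves the arch past the vertical strand. So it suffices to find $\tau'$ for $n=0$ and $n=1$, where it is the sum of all the weights.

For $n=0$, an odd crossing arc is formed when both triangles attach, which has weight $\bar qq$. For $n=1$, one is formed when the top triangle attaches and the row is not $\sA\sB$, which has weight $\bar q(1-\omega^2)$. In both cases $\tau'=1+3(b-1)=\tau$.
\end{proof}

\section{The mean current}\label{s:current}
Take physical parameters, and form an infinite strip from independent copies of the random tangle $T(u)$. All strings are almost surely finite, by the resetting blocks of Appendix \ref{app:PF}. Orient each crossing arc from top to bottom. The \textit{mean current} through an edge of a square is the expected signed number of passages of crossing arcs through it, counted positively downwards or to the right.

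Let $r_i=\lfloor(3i-1)/2\rfloor$, so that $r_1,r_2,\ldots=1,2,4,5,7,\ldots$ are the positive integers not divisible by 3. Define the symplectic characters
\begin{align}
\chi_m(z_1,\dots,z_m)=\frac{\det(\sin 2r_iz_j)_{i,j=1}^m}{\det(\sin2iz_j)_{i,j=1}^m},
\end{align}
which are symmetric polynomials in the $\cos2z_j$, and let
\begin{align}
U_n(z)=\log\frac{\chi_{n+1}(z,\zeta_1)\,\chi_{n+1}(z,\zeta_2)}{\chi_n(z)\,\chi_{n+2}(z,\zeta_1,\zeta_2)}.
\end{align}
The following are the formulas of \cite{dGNP}, in our parametrisation. They are identities between rational functions of $e^{2iu}$, $e^{2iz_j}$ and $e^{2i\zeta_i}$.

\begin{theorem}\label{thm:current}
The mean current through every horizontal edge is
\begin{align}
Y(u)=(-1)^{n+1}\frac{\sqrt3}{2}\,\frac{\partial}{\partial w}U_{n+2}(z,u-\lambda,w)\Big|_{w=u}, \label{eq:Y}
\end{align}
and the mean current through every vertical edge in row $j$ is
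\begin{align}
X_j=(-1)^{n+1}\frac{\sqrt3}{2}\,\frac{\partial}{\partial z_j}U_n(z). \label{eq:X}
\end{align}
\end{theorem}

\begin{proof}
Let $y(u)=\partial_bt(u)|_{b=1}$. We first express the currents in terms of $y$, and then compute $y$.

\smallskip
\noindent\textbf{Step 1:} the currents are $y(u)$ and $y(z_j)$.

At $b=1$, normalise $\psi=\psi(z)$ to have sum 1. It is the law of the pattern formed by the left half of the strip, and the right half has the mirror image of the law $\psi(-z)$. The vector $\psi$ is rational in the parameters and independent of $u$. By \eqref{eq:exchange} and uniqueness, the operators in \eqref{eq:exchange} act on $\psi(z)$ by the corresponding transpositions and sign changes of $z$.

For $0\le j\le n$, let $Y_j^{(1)}$ and $Y_j^{(2)}$ be the mean currents through the left and right horizontal edges of one tangle, at the level with $j$ rows above it. Each is a finite sum over a left pattern, a configuration of the tangle and a right pattern. Insert one of the operators in \eqref{eq:exchange} and its inverse beside the tangle, move the first through it, and absorb both into the half-strips. This preserves connectivity. It also leaves the marked edges untouched, provided the index of the operator is not $j$.

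Hence $Y_j^{(1)}$ and $Y_j^{(2)}$ are invariant under signed permutations of $z_1,\dots,z_j$, and of $z_{j+1},\dots,z_n$. In particular, they are invariant under $z\mapsto-z$. Reflection gives $Y_j^{(1)}(z)=Y_j^{(2)}(-z)$, so $Y_j^{(1)}=Y_j^{(2)}$.

The current is conserved at each square, and the strip is stationary, so $Y_j^{(1)}+Y_j^{(2)}$ does not depend on $j$. At $j=0$, it is the mean number of crossing arcs per tangle. Odd and even crossing arcs alternate, and first-order perturbation theory shows that $y(u)$ is the mean number of odd ones. Thus every horizontal edge carries the current $y(u)$.

The current through the left edge of row $j$ is independent of $u$. At $u=z_j$, the left square of this row is $\sA$, which joins that edge to a horizontal one. So this current is $y(z_j)$. By conservation, the same holds for the middle edge of the row.

\smallskip
\noindent\textbf{Step 2:} a characterisation of $y$.

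Differentiating Proposition \ref{prop:relations} at $b=1$ gives
\begin{align}
y=\frac{(c^2-\frac14)\,P_y(c)}{\Delta(c)},\quad \deg P_y\le n,\qquad y(i\infty)=3,\qquad y(z_j)+y(-z_j)=0. \label{eq:linear}
\end{align}
For generic parameters, these conditions have at most one solution. Indeed, the difference of two solutions has the form
\begin{align}
\frac{c^2-\frac14}{(c+\cos2\zeta_1)(c+\cos2\zeta_2)}\sum_{i=1}^n\frac{a_i}{c+\cos2z_i},
\end{align}
and the last condition in \eqref{eq:linear} is an $n\times n$ homogeneous linear system for the $a_i$. To see that its determinant is not identically zero, set $\cos2\zeta_1=-\cos2\zeta_2=\frac12$. The $(j,i)$ entry becomes $\sum_\pm(\cos(2z_j\pm\lambda)+\cos2z_i)^{-1}$. If $z_n\to\lambda$ with the other variables generic, only the $(n,n)$ entry diverges. The claim follows by induction on $n$.

\smallskip
\noindent\textbf{Step 3:} the function \eqref{eq:Y} satisfies \eqref{eq:linear}.

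Let $\epsilon_m$ be 1 for odd $m$ and 0 for even $m$. If $w,w'\to i\infty$ with $w-w'$ fixed, Laplace expansion gives
\begin{align}
\chi_{m+2}(z,w',w)\sim e^{-im(w+w')}\big(2\cos(w-w')\big)^{\epsilon_m}\chi_m(z). \label{eq:chiasym}
\end{align}
Hence $\chi_{m+2}(z,u-\lambda,u)$ is a polynomial in $c$ of degree $m$. It vanishes at $z_j=u+\lambda$, because the columns of the numerator for $u-\lambda$, $u$ and $u+\lambda$ sum to zero. This gives the known recursion \cite{DF}
\begin{align}
\chi_{m+2}(z,u-\lambda,u)=C_m\,\chi_m(z)\prod_{j=1}^m(c+\cos2z_j),\qquad C_m\ne0. \label{eq:chirec}
\end{align}
The products cancel in $U_{n+2}$, so
\begin{align}
U_{n+2}(z,u-\lambda,u)=U_n(z)+\text{constant}. \label{eq:Urec}
\end{align}

By \eqref{eq:Urec}, the derivatives of $U_{n+2}$ in its last two arguments are opposite at $(z,u-\lambda,u)$. Since $U_{n+2}$ is symmetric and even, this gives $Y(\lambda-u)=Y(u)$. By \eqref{eq:chirec}, $\Delta Y$ is then a polynomial in $c$. Evenness and $\pi$-periodicity in $w$ give $Y(0)=Y(\pi/2)=0$.

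By \eqref{eq:chiasym}, the logarithmic derivative of $\chi_{m+2}(z,u-\lambda,w)$ at $w=u$ tends to $-im-\sqrt3\,\epsilon_m$ as $u\to i\infty$. Combining the terms $m=n,n+1,n+2$ gives $Y(i\infty)=3$.

Finally, apply \eqref{eq:Urec} to the pair $(z_j-\lambda,z_j)$, treating $w$ as one of the other variables. This shows that $Y(z_j)$ equals the right side of \eqref{eq:X}. That expression is odd in $z_j$, while $Y(u)$ is even in $z_j$. Hence $Y(z_j)+Y(-z_j)=0$. By Step 2, $y=Y$, and Step 1 gives both formulas.
\end{proof}

\section{The generating function}\label{s:genfun}
We now take $z=0$ and $\zeta_1=\zeta_2=\pi/6$. Put $u=\lambda/2+ix/3$, so that $c=\cosh(2x/3)$, and regard $t$ as a function of $x$. Then $f_n=\frac12\log t(0)$, and Proposition \ref{prop:relations} gives
\begin{align}
t(x)=1+\frac{(c-\frac12)\,P_t(c)}{(c+\frac12)(c+1)^n}, \label{eq:tform}
\end{align}
where $P_t$ is a real polynomial of degree at most $n$ that depends continuously on $b$.

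Thus $t$ is even, is real on $\R$, has period $3\pi i$ and tends to $\tau$ as $\Re x\to\pm\infty$. Also $t(\pm i\pi/2)=1$. Its only possible poles are simple poles at $\pm i\pi$, and a pole of order at most $2n$ at $3\pi i/2$. Let
\begin{align}
t_\pm(x)=t(x\pm i\pi),\qquad d(x)=t\big(x+\tfrac{i\pi}2\big)\,t\big(x-\tfrac{i\pi}2\big)-1,\qquad \Phi=(\tau-1)^2(\tau+2).
\end{align}

\subsection{Location of zeros}

\begin{lemma}\label{lem:cubic}
We have $d(x)=O(x^{2n+2})$ as $x\to0$, and
\begin{align}
t\,t_+t_--t-t_+-t_-+2&=\Phi\coth^2x,\label{eq:cubic}\\
d\big(x+\tfrac{i\pi}2\big)\,d\big(x-\tfrac{i\pi}2\big)&=(t-1)^2+\Phi\,t\coth^2x.\label{eq:dd}
\end{align}
\end{lemma}

\begin{proof}
For small generic $z$, the matrix $T(u)T(-u)-1$ is even in $u$ and vanishes at $u=0,\pm z_1,\dots,\pm z_n$. Letting $z\to0$ shows that it is $O(u^{2n+2})$ at $z=0$. Since $T(-u)=T(u+\lambda)$, this is the first claim.

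The left side of \eqref{eq:cubic} is even and has period $i\pi$, so it is a rational function of $\cosh2x$. At $x=3\pi i/2+s$, it equals $t\,d(s)-t_+-t_-+2$, which tends to 0 with $s$. Its only other possible singularity, modulo $i\pi$, is a pole of order at most two at $x=0$. It is therefore a multiple of $\coth^2x$, and the limit $x\to\infty$ gives the multiple $\tau^3-3\tau+2=\Phi$. Expanding $(t\,t_+-1)(t\,t_--1)$ then gives \eqref{eq:dd}.
\end{proof}

Let $\mathcal S$ be the closed strip $|\Im x|\le\pi/2$.

\begin{lemma}\label{lem:zeros}
Suppose $b>1$ and $t>0$ on $\R$. Then the only zero of $d$ in $\mathcal S$ is at $x=0$, and it has order $2n+2$. The only poles of $d$ in $\mathcal S$ are simple poles at $\pm i\pi/2$.
\end{lemma}

\begin{proof}
For real $x$, the left side of \eqref{eq:dd} is $|d(x+i\pi/2)|^2$, and $\Phi>0$. So $d$ has no zeros on the edges of $\mathcal S$, and it has simple poles at $\pm i\pi/2$. It follows that $t$ has simple poles at $\pm i\pi$. Consider
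\begin{align}
\rho(x)=\frac{d(x+i\pi/2)}{t(x+i\pi)-1}=\frac{t\,t_+-1}{t_+-1},\qquad x\in\R.
\end{align}
The denominator does not vanish, since $t_+=1$ would give $t_-=1$, contradicting \eqref{eq:cubic}. At $x=0$, we have $\rho=t(0)>0$.

Suppose $\rho(x)=-s$ for some $s\ge0$. Then $t_+=(1+s)/(t+s)$ is real, so $t_-=t_+$. The left side of \eqref{eq:cubic} becomes
\begin{align}
(t_+-1)\big(t(t_++1)-2\big)=-(t_+-1)^2(t+2s)\le0,
\end{align}
which is a contradiction. Hence $\rho$ avoids $(-\infty,0]$. It also tends to $\tau+1>0$ at both ends of $\R$.

Consequently, the change in the argument of $d$ along $\Im x=\pi/2$ equals that of $t-1$ along $\Im x=\pi$, when both paths pass just below their simple poles. By conjugation, the same holds for the lines $\Im x=-\pi/2$ and $\Im x=-\pi$. Both functions have nonzero limits as $\Re x\to\pm\infty$, and neither has a pole between its two paths. By the argument principle, $d$ has as many zeros in $\mathcal S$ as $t-1$ has in $|\Im x|<\pi$.

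By \eqref{eq:tform}, $t-1$ has degree at most $n+1$ as a rational function of $c$. So it has at most $2n+2$ zeros in that strip. By Lemma \ref{lem:cubic}, $d$ already has this many at $x=0$.
\end{proof}

\subsection{Integral equations}
Let
\begin{align}
\K(x)=\frac1{2\pi\cosh x},\qquad S(x)=\tanh^{2n+1}(x/2)\,\tanh x,\qquad P=(t-1)^2\tanh^2x+\Phi\,t.
\end{align}
Note that $\int_\R\K=\frac12$, and that $0\le S\le1$ on $\R$.

\begin{proposition}\label{prop:integral}
For every $b>1$, we have on $\R$
\begin{align}
\log t=\K*\log(1+d),\qquad \log(d/S)=\K*\log P, \label{eq:TBA}
\end{align}
and
\begin{align}
1\le t\le\tau,\qquad 0\le d\le(\tau^2-1)S. \label{eq:bounds}
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the set of $b\ge1$ for which $t$ has no zero in $\mathcal S$. It contains 1, and it is open by \eqref{eq:tform}, since $\tau\ne0$.

If $b\in\mathcal I$ and $b>1$, then Lemma \ref{lem:zeros} applies. Since $d\to\tau^2-1>0$ at infinity, we get $d\ge0$ on $\R$. Then $|t|^2=1+d\ge1$ on the edges of $\mathcal S$, and the minimum principle gives $|t|\ge1$ throughout $\mathcal S$. This is a closed condition on $b$, so $\mathcal I$ is closed. Hence $\mathcal I=[1,\infty)$.

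The function $S$ has the same zeros and poles in $\mathcal S$ as $d$, and $|S(x\pm i\pi/2)|^2=\coth^2x$ for real $x$. Therefore $\log|t|$ and $\log|d/S|$ are bounded harmonic functions on $\mathcal S$, with boundary values $\frac12\log(1+d)$ and $\frac12\log P$. The Poisson formula for the strip gives \eqref{eq:TBA}.

Let $t_*$ and $d_*$ be the suprema of $t$ and $d$ on $\R$. From \eqref{eq:TBA}, we have $t_*^2\le1+d_*$ and $d_*^2\le(t_*-1)^2+\Phi t_*$. Eliminating $d_*$ gives $(t_*-1)^2(t_*+2)\le\Phi$, so $t_*\le\tau$. Then $P\le(\tau-1)^2+\Phi\tau=(\tau^2-1)^2$, which gives the bound on $d$.
\end{proof}

\subsection{Large width}

\begin{theorem}\label{thm:main}
For each $b>1$, as $n\to\infty$,
\begin{align}
f_n(b)=-\frac{\pi\,h(b)}{n+\frac12}+O\!\left(\frac{\log n}{n^3}\right).
\end{align}
\end{theorem}

\begin{proof}
In this proof, $C$ and all implied constants depend only on $b$. Put
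\begin{align}
m=2n+1,\qquad \ell=\log t,\qquad \varphi=\log(1+d),\qquad \xi=\log P,\qquad \mu(x)=\min(1,e^x/n).
\end{align}
For $x>0$, we have $\tanh(x/2)\le\exp(-2e^{-x})$. Hence \eqref{eq:bounds} gives
\begin{align}
0\le\varphi(x)\le C\tanh x\,\exp(-2me^{-x}),\qquad \int_0^\infty\varphi(x)\,e^{-kx}\,\dd x=O(n^{-k}),\quad k=1,2,3. \label{eq:phi}
\end{align}
Using $\K(x-s)\le e^{x-|s|}$ for $x\ge0$, together with $|\K'|\le\K$ and $P\ge\Phi$, we deduce that
\begin{align}
|\ell'|\le\ell\le C\mu,\qquad |\xi'|\le C\mu\qquad\text{on }[0,\infty). \label{eq:mu}
\end{align}

The function $\varphi$ is even and bounded. The function $\xi'$ is odd, and it is integrable by \eqref{eq:tform}. By \eqref{eq:TBA},
\begin{align}
\int_0^\infty\varphi\left(\frac{d'}d-\frac{S'}S\right)\dd x-\int_0^\infty\ell\,\xi'\,\dd x
&=\int_0^\infty\big(\varphi\,(\K*\xi')-\xi'\,(\K*\varphi)\big)\,\dd x\nonumber\\
&=-2\int_0^\infty\!\!\int_0^\infty\K(x+s)\,\varphi(x)\,\xi'(s)\,\dd x\,\dd s. \label{eq:trick}
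\end{align}
The last expression is $O(n^{-2}\log n)$, by \eqref{eq:phi}, \eqref{eq:mu} and $\int_0^\infty\mu(s)e^{-s}\,\dd s=(1+\log n)/n$. We now evaluate the three terms on the left.

First,
\begin{align}
\frac{S'}S=\frac m{\cosh x}+\frac{me^{-x}+1}{\sinh x\cosh x}.
\end{align}
By \eqref{eq:TBA} at $x=0$, and by \eqref{eq:phi}, this gives
\begin{align}
\int_0^\infty\varphi\,\frac{S'}S\,\dd x=\pi m\,\ell(0)+O(n^{-2}).
\end{align}

Second, since $d$ runs from $0$ to $\tau^2-1$,
\begin{align}
\int_0^\infty\varphi\,\frac{d'}d\,\dd x=\int_0^{\tau^2-1}\frac{\log(1+s)}s\,\dd s.
\end{align}

Third, let $g=\Phi-2=\tau^3-3\tau$ and $\xi_0=\log(t^2+gt+1)$. Then $|\xi-\xi_0|\le C\mu^2e^{-2x}$. Integrating by parts and using \eqref{eq:mu}, we find $\int_0^\infty\ell\,(\xi-\xi_0)'\,\dd x=O(n^{-2})$. In $\int_0^\infty\ell\,\xi_0'\,\dd x$, we substitute $s=t(x)$. The lower limit $t(0)=1+O(n^{-1})$ may be replaced by 1, at a further cost of $O(n^{-2})$.

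Substituting these into \eqref{eq:trick} gives $\pi m\,\ell(0)=I(\tau)+O(n^{-2}\log n)$, where
\begin{align}
I(\tau)=\int_0^{\tau^2-1}\frac{\log(1+s)}s\,\dd s-\int_1^\tau\frac{(2s+g)\log s}{s^2+gs+1}\,\dd s. \label{eq:I}
\end{align}
By Appendix \ref{app:int}, $I(\tau)=-4\pi^2h(b)$. Since $f_n=\frac12\ell(0)$, the theorem follows.
\end{proof}

\subsection{Cumulants}

\begin{theorem}\label{thm:cumulants}
There is an $\varepsilon_0>0$ such that every $f_n$ extends analytically to the disc $|b-1|<\varepsilon_0$, and $nf_n\to-\pi h$ locally uniformly on this disc. Hence the $k$th cumulant $\kappa_k(N_M)$ satisfies
\begin{align}
\lim_{n\to\infty}\lim_{M\to\infty}\frac nM\,\kappa_k(N_M)=-\pi\,\frac{\dd^k}{\dd s^k}h(e^s)\Big|_{s=0}
\end{align}
for every $k\ge1$. The limits for $k=1$ and $k=2$ are $\frac{\sqrt3}4$ and $\frac{\sqrt3}2-\frac9{4\pi}$.
\end{theorem}

\begin{proof}
Let $\varepsilon=b-1$, so that $\Phi=27b\varepsilon^2$. For a complex continuous function $\eta$ on $\R$ with $\|\eta\|_\infty\le3.2$, and for small complex $\varepsilon$, define
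\begin{align}
\Theta_\varepsilon(\eta)&=S\exp\Big(\K*\log\big(\eta^2\tanh^2x+27b(1+\varepsilon\eta)\big)\Big),\\
F_\varepsilon(\eta)&=\varepsilon^{-1}\Big(\exp\big(\K*\log(1+\varepsilon\,\Theta_\varepsilon(\eta))\big)-1\Big),
\end{align}
using principal logarithms. At $\varepsilon=0$, we have $F_0=\K*\Theta_0$ and $|\Theta_0|\le\sqrt{27+3.2^2}<6.11$. So $\|F_0\|_\infty<3.06$, and the derivative of $F_0$ with respect to $\eta$ has norm at most
\begin{align}
\frac14\cdot6.11\cdot\frac{6.4}{27-3.2^2}<0.6.
\end{align}
The width $n$ enters only through $S$, and $0\le S\le1$. Hence there is an $\varepsilon_0>0$, independent of $n$, such that $F_\varepsilon$ is a uniform contraction of this ball for $|\varepsilon|<\varepsilon_0$. Its fixed point $\eta_\varepsilon$ is analytic in $\varepsilon$, and $|\eta_\varepsilon(0)|\le C(\K*S)(0)\le C'/n$ with absolute constants.

For real $\varepsilon>0$, Proposition \ref{prop:integral} says that $(t-1)/\varepsilon$ takes values in $[0,3]$ and is fixed by $F_\varepsilon$. Therefore $f_n=\frac12\log(1+\varepsilon\eta_\varepsilon(0))$ for such $\varepsilon$. Since $f_n$ is real analytic, this formula gives its extension to the disc. The functions $nf_n$ are uniformly bounded there, so Theorem \ref{thm:main} and Vitali's theorem give the convergence.

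The statement about cumulants follows from \eqref{eq:perc}. The first two values follow from $-\pi h'(b)=9\vartheta/(8\pi\sin\vartheta)$ and $\dd\vartheta/\dd b=-3/(2\sin\vartheta)$, evaluated at $\vartheta=\pi/3$.
\end{proof}

\section{Discussion}
Weighting crossing arcs by the parity of their endpoints turned the number of crossing clusters into a parameter of a commuting family of transfer tangles. This parameter enters the functional relations only through the limit $t(i\infty)=3b-2$. The linearised relations gave the current at every finite width. The full relations, together with a count of zeros, gave the free energy for $b>1$ and all the limiting cumulants.

As a check, the linearised relations at the homogeneous point give the mean densities $f_n'(1)=\frac14$, $\frac{13}{80}$ and $\frac{107}{896}$ for $n=1,2,3$. The first two are easily confirmed from the Markov chain on patterns. In decimals, these are $0.250$, $0.163$ and $0.119$, while $\sqrt3/(4n+2)$ gives $0.289$, $0.173$ and $0.124$.

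The range $0<b\le1-\varepsilon_0$ is not covered. For $b<\frac23$, we have $t(0)>0>\tau$, so $t$ has real zeros, and the integral equations must be modified to include them. It would also be natural to treat the dilute model, whose current was studied by Feh\'er and Nienhuis \cite{FN}. There, a triangle may attach a single string to the boundary, and the dilute ghost algebra provides the corresponding bookkeeping.

\appendix
\section{The leading eigenvalue}\label{app:PF}
Take physical parameters and $b>0$, so that $T(u)$ is a non-negative matrix. Call a block of $n$ consecutive tangles \textit{resetting} if all its squares are $\sA$ and all its triangles attach. Such a block sends every pattern to a positive multiple of the pattern $\sigma_*$ in which all nodes are joined to the top. A single such tangle sends $\sigma_*$ to a multiple of itself. Hence the set $\mathcal C$ of patterns reachable from $\sigma_*$ is closed, irreducible and aperiodic. By the Perron-Frobenius theorem, $T(u)$ has a simple, strictly dominant eigenvalue $t_0$ on the span of $\mathcal C$, with a positive eigenvector.

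Consider sequences of $m$ blocks, applied to a given pattern. Changing one block, or the initial pattern, alters only a bounded number of strings. It therefore changes the weight of the sequence by a factor bounded independently of $m$.

This has two consequences. The total weight is $O(t_0^{mn})$ for every initial pattern. Also, under the normalised weights, each block is resetting with conditional probability at least some $\delta>0$, given all the other blocks. A sequence ending outside $\mathcal C$ has no resetting block, so such sequences have total weight $O((1-\delta)^mt_0^{mn})$.

Thus the spectral radius on the quotient by the span of $\mathcal C$ is less than $t_0$, and $t_0$ is simple and strictly dominant on $V_n$. Its left eigenvector is positive on every pattern, since every pattern leads to $\sigma_*$. In particular, the leading term in \eqref{eq:perc} does not vanish.

\section{Evaluation of an integral}\label{app:int}
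We evaluate \eqref{eq:I}. With $g=\tau^3-3\tau$, we have
\begin{align}
\tau^2+g\tau+1=(\tau^2-1)^2,\qquad 2\tau+g=\tau(\tau^2-1),\qquad g'(\tau)=3(\tau^2-1).
\end{align}
Differentiating \eqref{eq:I} and integrating by parts once, we find
\begin{align}
I'(\tau)=(4-1-3)\,\frac{\tau\log\tau}{\tau^2-1}+3(\tau^2-1)\int_1^\tau\frac{\dd s}{s^2+gs+1}.
\end{align}
For $1<\tau<2$, write $\tau=2\cos\vartheta$ with $0<\vartheta<\pi/3$. Then $g=2\cos3\vartheta$ and $\tau^2-1=\sin3\vartheta/\sin\vartheta$. The remaining integral is
\begin{align}
\frac{\arg(1+e^{3i\vartheta})-\arg(\tau+e^{3i\vartheta})}{\sin3\vartheta}=\frac{\frac32\vartheta-\vartheta}{\sin3\vartheta}.
\end{align}
Hence $I'(\tau)=3\vartheta/(2\sin\vartheta)$, that is, $\dd I/\dd\vartheta=-3\vartheta$.

The second integral in \eqref{eq:I} lies between $0$ and $\log\tau\cdot\log\big((\tau^2-1)^2/\Phi\big)$, so $I\to0$ as $\tau\to1$. Therefore $I=(\pi^2-9\vartheta^2)/6=-4\pi^2h(b)$. Both sides are analytic for $\tau>1$, so this holds for all $b>1$.

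\end{document}
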